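\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts,amssymb,amsmath,enumerate,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\tm}{t_{\max}}
\newcommand{\cut}[1]{\langle #1\rangle}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\begin{document}
\title[Lipschitz operators with compact square]{Lipschitz operators with compact square and no approximate fixed points, with an application to nonlocal parabolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 47H10, secondary 47H09, 47H11, 35K51}
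\keywords{Asymptotic fixed point conjecture, compact iterate, Lipschitz map, fixed point index, nonlocal initial condition, nonexistence}

\begin{abstract}
Schauder's theorem is known to hold for continuously differentiable maps that have a compact iterate. We show that it fails for Lipschitz maps. We construct a Lipschitz self-map of the Hilbert ball whose square is compact and which moves every point by at least a fixed positive distance. In particular the asymptotic fixed point conjecture is false. If higher iterates are allowed, then the Lipschitz constant can be any number greater than one, and this is sharp. An example that is Lipschitz up to a logarithmic factor exists in every infinite-dimensional Banach space. We deduce that the Granas fixed point index has no extension to Lipschitz maps with compact square, and we give a non-existence result for parabolic systems with nonlocal initial conditions.
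\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the equation
\begin{equation}\label{eq:fix}
F(x)=x,\qquad x\in C,
\end{equation}
where $C$ is a nonempty closed bounded convex subset of a Banach space and $F\colon C\to C$ is a continuous map, some iterate $F^n$ of which is compact. Here a continuous map is called \emph{compact} if its range is relatively compact.

Such maps occur in the study of the parabolic system
\begin{equation}\label{eq:parabolic}
\begin{cases}
u_t-\Delta u=f(t,x,u,v), & (t,x)\in(0,\tm)\times\Omega,\\
v_t-\Delta v=g(t,x,u,v), & (t,x)\in(0,\tm)\times\Omega,\\
u=v=0, & (t,x)\in(0,\tm)\times\partial\Omega,\\
u(0,\cdot)=\alpha(u,v),\quad v(0,\cdot)=\beta(u,v).
\end{cases}
\end{equation}
Infante and Maciejewski \cite{IM} obtained positive solutions of \eqref{eq:parabolic} by means of the Granas fixed point index. They observed that the natural solution operator $M$ is completely continuous only if $\alpha$ and $\beta$ are, which excludes even the periodic problem. For their class of nonlocal conditions, however, $M^2$ is completely continuous (see Remark~\ref{rem:M2}). In \cite{IM} the difficulty is overcome by using the structure of the problem to build a completely continuous operator with the same fixed points as $M$. One would like to know whether this step is necessary, or whether Schauder's theorem and the index extend to all operators with a compact iterate.

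The first part of this question is the \emph{asymptotic fixed point conjecture}, which asserts that \eqref{eq:fix} always has a solution. We refer to \cite{MPN,St2} for its long history and to \cite[Conjecture~1]{Ba} for the formulation used here. The conjecture is known to hold for locally compact maps by the work of Browder \cite{Br1,Br2}, and for condensing maps by the work of Nussbaum \cite{Nu} and of Hale and Lopes \cite{HL}. It also holds for maps that are of class $C^1$ near their attractor, see Nussbaum \cite{Nu}, Tromba \cite{Tr} and Mallet-Paret and Nussbaum \cite{MPN}. Steinlein \cite{St1} related the general case to estimates of Borsuk--Ulam type for free actions of cyclic groups. In connection with this circle of problems Horn \cite{Ho} posed a coincidence conjecture for commuting maps, which was recently disproved by Temur \cite{Te}. A proof of the asymptotic conjecture has been announced in the preprint \cite{Pre}.

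Here we show that the conjecture, as formulated above, is false, and that the $C^1$ theorem does not extend to \emph{Lipschitz} maps. Theorem~\ref{thm:main} provides a Lipschitz self-map $F$ of the Hilbert ball such that
\[
F^2\ \text{is compact}\qquad\text{and}\qquad \inf_x\|F(x)-x\|>0 .
\]
The exponent $2$ cannot be lowered, by Schauder's theorem. The same result holds in every Banach space that contains $c_0$ or a complemented copy of some $\ell^p$. In an arbitrary infinite-dimensional Banach space we obtain it with the modulus of continuity $\delta\log(2+1/\delta)$. We then prove that a compact iterate guarantees a fixed point for $\ell$-Lipschitz self-maps of the Hilbert ball if and only if $\ell\le1$ (Corollary~\ref{cor:sharp}).

The second part of the question has a negative answer as well. Our map is homotopic to a constant through Lipschitz maps with compact square, so that no fixed point index exists for this class (Corollary~\ref{cor:index}). In the case of the system \eqref{eq:parabolic} we exhibit Lipschitz nonlocal conditions for which $M^2$ is compact and $M$ satisfies the upper and lower bounds required in \cite{IM}, and yet there is no solution (Theorem~\ref{thm:pde}).

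Three ingredients of the construction come from earlier work. The first is Kinoshita's contractible continuum without the fixed point property \cite{Ki}. The second is the infinite fan of triangles with which Lin and Sternfeld \cite{LS} produced Lipschitz maps without approximate fixed points; their theorem makes no assertion about compact iterates. The third is the use of finite coverings by sets disjoint from their images, which is central to Steinlein's approach \cite{St1}. We prove the versions that we need in Subsection~\ref{sub:aux}. The new point is the way in which they are coupled in Subsection~\ref{sub:model}.

\section{Abstract non-existence theorems}

We begin with the statement of the main result.

\begin{thm}\label{thm:main}
Let $E$ be a real Banach space, let $E_0\subset E$ be an infinite-dimensional closed subspace and let $B_0$ be the closed unit ball of $E_0$. There exist a compact set $A\subset B_0$ and maps $F_t\colon E\to B_0$, $t\in[0,1]$, such that:
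\begin{enumerate}[\upshape (i)]
\item $F_t(F_t(E))\subset A$ for every $t\in[0,1]$;
\item $\inf_{x\in E}\|F_0(x)-x\|>0$ and $F_1\equiv0$;
\item $\|F_t(x)-F_{\tilde t}(\tilde x)\|\le c\,\delta\log(2+1/\delta)$, where $\delta=|t-\tilde t|+\|x-\tilde x\|>0$ and $c$ is a constant.
\end{enumerate}
If $E_0$ is isomorphic to $c_0$, or if $E_0$ is complemented in $E$ and isomorphic to $\ell^p$ for some $1\le p<\infty$, then the map $(t,x)\mapsto F_t(x)$ can be chosen to be Lipschitz.
\end{thm}

In what follows $\N=\{0,1,2,\dots\}$, $a_+=\max\{a,0\}$ and
\[
\cut a=\min\{1,a_+\}\qquad\text{for }a\in[-\infty,\infty].
\]
For vectors, inequalities and the operations $\min$, $\max$, $(\cdot)_+$, $\cut\cdot$ are understood coordinatewise. The letter $c$ denotes constants that may change from line to line. We shall repeatedly use the estimate
\begin{equation}\label{eq:scale}
\bigl|\cut{a/\eps}-\cut{\tilde a/\tilde\eps}\bigr|\le\frac{|a-\tilde a|+|\eps-\tilde\eps|}{\max\{\eps,\tilde\eps\}}\qquad(a,\tilde a\in\R,\ \eps,\tilde\eps>0).
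\end{equation}
To check it, suppose that $\eps\ge\tilde\eps$ and note that $|\cut{a/\eps}-\cut{\tilde a/\eps}|\le|a-\tilde a|/\eps$ and $0\le\cut{\tilde a/\tilde\eps}-\cut{\tilde a/\eps}\le1-\tilde\eps/\eps$.

\subsection{Two auxiliary maps}\label{sub:aux}
The first Lemma is a Lipschitz version of Kinoshita's example. We put $B=[-1,1]^3$.

\begin{lem}\label{lem:seed}
There exist a compact set $X\subset B$ with $0\in X$ and a Lipschitz map $[0,1]\times B\to B$, $(s,z)\mapsto h_s(z)$, such that:
\begin{enumerate}[\upshape (a)]
\item $h_s(X)\subset X$ for every $s$;
\item $h_s$ has no fixed point in $X$ for $s\le1/2$;
\item $h_s\equiv0$ for $s\ge3/4$.
\end{enumerate}
\end{lem}

\begin{proof}
Identify $\R^3$ with $\mathbb C\times\R$ and let $\D$ be the closed unit disc. Put
\[
\gamma(\theta)=(1-e^{-\theta})e^{i\theta},\qquad \Gamma=\gamma([0,\infty))\cup\partial\D,\qquad X=(\D\times\{0\})\cup(\Gamma\times[0,1]).
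\]
For $(t,w)\in([-1,1]\times\Gamma)\cup(\{-1\}\times\D)$ define
\[
R_t(w)=e^{it}\frac{w}{|w|}\bigl(1-e^{-t}(1-|w|)\bigr)_+\quad\text{if }w\ne0,\qquad R_t(0)=\gamma(t_+).
\]
Then $R_t$ rotates $\partial\D$ by the angle $t$, and $R_t(\gamma(\theta))=\gamma((\theta+t)_+)$. In particular $R_t(\Gamma)\subset\Gamma$.

The map $R_{-1}$ vanishes for $|w|\le\kappa:=1-e^{-1}$ and is Lipschitz on $\D$. The map $(t,w)\mapsto R_t(w)$ is Lipschitz on $[-1,1]\times\Gamma$. Indeed, for $|w|\ge1/4$ this is clear from the formula, while for $|w|\le1/2$ we have $w=\gamma(\theta)$, where $\theta=-\log(1-|w|)$ is a Lipschitz function of $w$.

Now set
\[
\varphi(w,y)=\Bigl(R_{2y-1}(w),\ \cut{2y+(\kappa-|w|)_+}\Bigr),\qquad (w,y)\in X.
\]
If $w\in\Gamma$, then $\varphi(w,y)\in\Gamma\times[0,1]$. If $w\notin\Gamma$, then $y=0$, and the second component is positive only if $|w|<\kappa$, in which case the first component is $0\in\Gamma$. Hence $\varphi(X)\subset X$. The map $\varphi$ is Lipschitz on each of the two pieces of $X$. It is therefore Lipschitz on $X$, since $(w,0)$ and $(\tilde w,\tilde y)\in\Gamma\times[0,1]$ can be compared through the common point $(\tilde w,0)$.

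If $\varphi(w,y)=(w,y)$, then either $y=1$ and $R_1(w)=w$, or $y=0$, $|w|\ge\kappa$ and $R_{-1}(w)=w$. Both cases are impossible, because the modulus changes if $|w|<1$ and the argument changes if $|w|=1$. Thus $\varphi$ has no fixed point in $X$.

Extend $\varphi$ coordinatewise to a Lipschitz map $B\to B$. The maps
\[
k_t(w,y)=(\cut{2-2t}w,\cut{1-2t}y),\qquad t\in[0,1],
\]
leave both $B$ and $X$ invariant, $k_0$ is the identity and $k_1\equiv0$. It suffices to take $h_s=k_{\cut{4s-2}}\circ\varphi$.
\end{proof}

Let $W=[0,1]^\N$ be endowed with the \emph{supremum} distance, and let $e_j$ be the unit vectors. For $\theta\ge0$ put $\omega(\theta)=\sum_j(1-|\theta-j|)_+e_j$, and consider the fan
\[
\Lambda=\{y\,\omega(\theta):\ 0\le y\le1,\ \theta\ge0\}.
\]
It consists of the vectors $u\in W$ that are supported on at most two consecutive indices and whose \emph{mass} $y=\sum_ju_j$ is at most $1$. We write $\one=(1,\dots,1)\in\R^q$, and $|a|=\max_k|a_k|$ for $a\in\R^q$.

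\begin{lem}\label{lem:clock}
There exist an integer $q$ and Lipschitz maps $T\colon W\to\Lambda$ and $\chi\colon W\to[0,1]^q$ such that
\begin{equation}\label{eq:colour}
|\chi(w)|=1\quad\text{and}\quad\chi(w)+\chi(Tw)\le\one\qquad\text{for all }w\in W.
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: a retraction onto $\Lambda$.} For $w\in W$ let
\[
m(w)=\sup_{|i-j|\ge2}\min\{w_i,w_j\},\qquad u_j=(w_j-m(w))_+,\qquad \pi(w)=\frac{u}{\max\{1,\sum_ju_j\}}.
\]
Two indices in the support of $u$ differ by at most $1$. It follows that $\pi$ is a Lipschitz retraction of $W$ onto $\Lambda$. Note that $\pi(w)\le w$.

\emph{Step 2: a self-map of $\Lambda$.} For $u=y\,\omega(\theta)$ define
\[
T_0u=\begin{cases}
\pi\bigl((1-4y)e_0+4y\,\omega((\theta-1)_+)\bigr), & y\le1/4,\\[2pt]
\omega\bigl((\theta+\frac{8y-5}{3})_+\bigr), & y\ge1/4.
\end{cases}
\]
The two formulae agree for $y=1/4$. The first is Lipschitz in $u$, because $y\,\omega((\theta-1)_+)$ is the image of $u$ under the linear map given by $e_0\mapsto e_0$ and $e_j\mapsto e_{j-1}$ for $j\ge1$. The second is Lipschitz in $u$, because $\omega(\theta)=u/y$ and $\|\omega(\theta)-\omega(\tilde\theta)\|_\infty$ is comparable with $\min\{1,|\theta-\tilde\theta|\}$. If $u$ and $\tilde u$ have masses $y<1/4<\tilde y$, then we compare them through $\tilde u/(4\tilde y)$, whose distance from $\tilde u$ is at most $\tilde y-y\le4\|u-\tilde u\|_\infty$. Hence $T_0$ is Lipschitz on $\Lambda$.

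\emph{Step 3: the motion is detected by five coordinates.} Define the Lipschitz map $\psi\colon\Lambda\to[0,1]^5$ by
\[
\psi(u)=\Bigl(u_0,\ \sum_{j}u_{4j},\ \sum_{j}u_{4j+1},\ \sum_{j}u_{4j+2},\ \sum_{j}u_{4j+3}\Bigr).
\]
The value $\psi(u)$ determines $u_0$, the mass $y$ and, if $y>0$, the class of $\theta$ modulo $4$. We claim that $\psi(T_0u)\ne\psi(u)$ for every $u=y\,\omega(\theta)$. Assume the contrary, so that $T_0u$ has mass $y$.
\begin{itemize}
\item If $y\ge1/4$, then $T_0u$ has mass $1$. Hence $y=1$ and $T_0u=\omega(\theta+1)$, a contradiction.
\item If $y=0$, or if $y<1/4$ and $\theta\le2$, then the argument of $\pi$ belongs to $\Lambda$ and has mass $1$. Hence $T_0u$ has mass $1\ne y$, a contradiction.
\item If $0<y<1/4$ and $\theta>2$, then $(T_0u)_0=u_0=0$. Since $\pi(w)\le w$, the support of $T_0u$ is contained in that of $\omega(\theta-1)$. Hence $T_0u=y\,\omega(\theta')$ with $0<\theta-\theta'<2$, a contradiction.
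\end{itemize}
The positive function $\|\psi(T_0u)-\psi(u)\|_\infty$ is continuous in $(y,\theta)\in[0,1]\times[0,\infty)$ and is $4$-periodic in $\theta$ for $\theta\ge3$. It is therefore bounded below by some number $4\eta>0$.

\emph{Step 4: conclusion.} Let $b_1,\dots,b_q$ be an $\eta$-net of $[0,1]^5$ for the maximum norm. Put $T=T_0\circ\pi$ and
\[
\chi_k(w)=\cut{2-\eta^{-1}\|\psi(\pi w)-b_k\|_\infty},\qquad k=1,\dots,q.
\]
For every $w$, some $\chi_k(w)$ equals $1$. Moreover $\chi_k(w)$ and $\chi_k(Tw)$ cannot both be positive, since this would give $\|\psi(T_0\pi w)-\psi(\pi w)\|_\infty<4\eta$. This proves \eqref{eq:colour}.
\end{proof}

\subsection{A model operator}\label{sub:model}
Fix a number $L\ge2$ that is a Lipschitz constant, for the Euclidean norm, of all the maps $h_s$. Let
\[
\Sigma=\bigl\{\tau=(\tau_i)_{i\in\N}:\ \tau_i\in[0,1]^q,\ \tau_i+\tau_{i+7}\le\one\ \text{ for all }i\bigr\},\qquad Q=B\times\Sigma.
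\]
We identify $(z,\tau)\in Q$ with the sequence $(z,(L^{-i}\tau_i)_{i\in\N})$ of real numbers. Then $Q$ is a compact convex subset of $\ell^1$, and $\|\cdot\|_p$ denotes the $\ell^p$-norm under this identification.

For $x=(z,\tau)\in Q$ put
\[
\eps(x)=\tfrac12\operatorname{dist}(z,X)\in[0,1),\qquad \sigma(x)=\max_{i\in\N}L^{-i}\,(4|\tau_i|-3)_+ .
\]
Both functions are Lipschitz with respect to $\|\cdot\|_\infty$, and $\sigma$ is nondecreasing in $\tau$. If $\eps(x)>0$, we define
\[
d(x)=-\log_L\eps(x)>0,\qquad \lambda(x)=\log_L\frac{\eps(x)}{\sigma(x)}\in(-\infty,\infty],
\]
and if $\eps(x)=0$, we put $\lambda(x)=-\infty$. The set
\[
\K=\{x\in Q:\ \lambda(x)\le-3\}=\{x\in Q:\ \eps(x)\le L^{-3}\sigma(x)\}
\]
is compact. Finally, for $t\in[0,1]$ we define $\Theta_t\colon Q\to Q$ by
\[
\Theta_t(z,\tau)=\bigl(h_s(z),\,(\tau_{i+7})_{i\in\N}\bigr),\qquad\text{where }s=\max\{t,|\tau_0|,\dots,|\tau_6|\}.
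\]
The map $(t,x)\mapsto\Theta_t(x)$ is Lipschitz for each norm $\|\cdot\|_p$.

\begin{rem}
The sequence $\tau$ may be read as a schedule. A large entry is an order to reset $z$ to the point $0\in X$, and $\Theta_t$ executes the first seven entries. A point $z\notin X$ carries the deadline $d$, and $\lambda$ measures by how much the first reset misses it. The schedule advances faster than the deadline does. A late schedule will be corrected by inserting a reset, and the noncompact variable $w\in W$ serves only to select a coordinate of $\tau_i$ in which this can be done without leaving $\Sigma$. After two steps the schedule is on time and $w$ can be discarded.
\end{rem}

\begin{lem}\label{lem:step}
\begin{enumerate}[\upshape (a)]
\item For all $x\in Q$ and $t\in[0,1]$ we have
\[
\eps(\Theta_tx)\le L\,\eps(x)\qquad\text{and}\qquad\lambda(\Theta_tx)\le\lambda(x)-6 .
\]
\item $\Theta_0$ has no fixed point in $\K$.
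\end{enumerate}
\end{lem}

\begin{proof}
(a) The first inequality holds because $h_s$ is $L$-Lipschitz and $h_s(X)\subset X$. The second is trivial if $\eps(\Theta_tx)=0$. Otherwise $\eps(x)>0$ and, by Lemma~\ref{lem:seed}(c), $|\tau_i|<3/4$ for $i\le6$. Then $\sigma(\Theta_tx)=L^7\sigma(x)$, and the second inequality follows from the first.

(b) If $x=(z,\tau)\in\K$ is fixed, then $\tau_{i+7}=\tau_i$, so that $|\tau_i|\le1/2$ for all $i$. Hence $\sigma(x)=0$, and $x\in\K$ gives $z\in X$. Now $z=h_s(z)$ with $s\le1/2$, which contradicts Lemma~\ref{lem:seed}(b).
\end{proof}

We now define the correction $\rho_w(x)$ for $w\in W$ and $x=(z,\tau)\in Q$. If $\eps(x)=0$, we put $\rho_w(x)=x$. Otherwise we write $d=d(x)$ and $\zeta(t)=\min\{\cut t,\cut{3-t}\}$, and we set, successively,
\begin{align}
U_i&=\min\Bigl\{\one,\ \bigl(\cut{d-i}+\cut{-1-\lambda(x)}\bigr)\one+\cut{d+5-i}\,\chi(w)\Bigr\}, & \bar\tau_i&=\min\{\tau_i,U_i\},\label{eq:U}\\
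V_i&=\cut{\lambda(z,\bar\tau)-3}\,\zeta(i-d-7)\,\chi(Tw), & \hat\tau_i&=\max\{\bar\tau_i,V_i\},\label{eq:V}
\end{align}
and $\rho_w(x)=(z,\hat\tau)$. Here $\bar\tau\in\Sigma$, because $0\le\bar\tau\le\tau$. Observe that
\begin{equation}\label{eq:early}
U_i=\one\quad\text{and}\quad V_i=0\qquad\text{for }i\le d-1 .
\end{equation}

\begin{lem}\label{lem:correct}
Let $x\in Q$, $w\in W$ and $t\in[0,1]$.
\begin{enumerate}[\upshape (a)]
\item If $\lambda(x)\le-2$, then $\rho_w(x)=x$.
\item $\rho_w(x)\in Q$ and $\lambda(\rho_w(x))\le9$.
\item The point $x'=\Theta_t(\rho_w(x))$ satisfies $\lambda(x')\le3$ and $\rho_{Tw}(x')=x'$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\eps(x)=0$, then $\eps(x')=0$ and there is nothing to prove. Let $\eps(x)>0$.

(a) In this case $U_i=\one$ for all $i$. Thus $\bar\tau=\tau$, and then $V=0$.

(b) Suppose first that $\lambda(x)\le-1$, that is $\sigma(x)\ge L^{1-d}$. The maximum defining $\sigma(x)$ is then attained at an index $i\le d-1$. By \eqref{eq:early} we have $\sigma(z,\bar\tau)=\sigma(x)$. Therefore $V=0$, $\hat\tau=\bar\tau\in\Sigma$ and $\lambda(\rho_w(x))=\lambda(x)\le-1$.

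Suppose now that $\lambda(x)>-1$. Then $U_i=\cut{d+5-i}\chi(w)$ for $i\ge d$, while $V_i$ vanishes outside the interval $I=(d+7,d+10)$. Consequently
\begin{equation}\label{eq:shape}
\hat\tau_i\le\chi(w)\ \text{ for }d\le i\le d+7,\qquad \hat\tau_i=V_i\le\chi(Tw)\ \text{ for }i\ge d+5,
\end{equation}
and $\hat\tau_i=0$ for $i\ge d+10$. We check that $\hat\tau_i+\hat\tau_{i+7}\le\one$.
\begin{itemize}
\item If neither $i$ nor $i+7$ belongs to $I$, then $\hat\tau_i+\hat\tau_{i+7}\le\tau_i+\tau_{i+7}\le\one$.
\item If $i\in I$, then $\hat\tau_{i+7}=0$.
\item If $i+7\in I$, then $\hat\tau_i+\hat\tau_{i+7}\le\chi(w)+\chi(Tw)\le\one$ by \eqref{eq:shape} and \eqref{eq:colour}.
\end{itemize}
Thus $\rho_w(x)\in Q$. If $\lambda(z,\bar\tau)\le4$, then $\lambda(z,\hat\tau)\le4$, because $\hat\tau\ge\bar\tau$. If $\lambda(z,\bar\tau)>4$, take an integer $i\in[d+8,d+9]$. Then $V_i=\chi(Tw)$ and $|\hat\tau_i|=1$. It follows that $\sigma(z,\hat\tau)\ge L^{-d-9}$, that is $\lambda(z,\hat\tau)\le9$.

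(c) The inequality $\lambda(x')\le3$ follows from (b) and Lemma~\ref{lem:step}(a). By (a) we may assume that $\lambda(x')>-2$. Then $\lambda(\rho_w(x))>4$, so that we are in the second case of the proof of (b).

Write $x'=(z',\tau')$ and $d'=d(x')$, and let $U'$, $V'$ be the sequences that define $\rho_{Tw}(x')$. By Lemma~\ref{lem:step}(a) we have $d'\ge d-1$. For $i\le d'-1$ we have $U'_i=\one$. For $i>d'-1$ we have $i+7>d+5$, so \eqref{eq:shape} gives $\tau'_i=\hat\tau_{i+7}\le\chi(Tw)$. Moreover $\tau_i'=0$ unless $i<d+3\le d'+4$. Hence
\[
\tau'_i\le\cut{d'+5-i}\,\chi(Tw)\le U'_i .
\]
Therefore the operation \eqref{eq:U} leaves $\tau'$ unchanged. Since $\lambda(x')\le3$, we then have $V'=0$.
\end{proof}

We can now introduce the model operator. For $x\in Q$ and $v\in\ell^\infty$ put
\[
\mu(x)=\eps(x)\,\cut{\lambda(x)+3},\qquad
w(x,v)=\begin{cases}\cut{v/\eps(x)}, & \eps(x)>0,\\ 0, & \eps(x)=0.\end{cases}
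\]
Note that $\mu=0$ on $\K$, and that $\mu(x)=\eps(x)$ if $\lambda(x)\ge-2$. Define $G_t\colon Q\times\ell^\infty\to Q\times\Lambda$ by
\begin{equation}\label{eq:G}
G_t(x,v)=\bigl(x',\ \mu(x')\,Tw\bigr),\qquad\text{where }w=w(x,v)\text{ and }x'=\Theta_t(\rho_w(x)).
\end{equation}

\begin{prop}\label{prop:square}
For every $t\in[0,1]$ the range of $G_t\circ G_t$ is contained in $\K\times\{0\}$, and so is the range of $G_1$. The map $G_0$ has no fixed point.
\end{prop}

\begin{proof}
Let $(x',v')=G_t(x,v)$, $w=w(x,v)$ and $w'=w(x',v')$. We claim that $\rho_{w'}(x')=x'$. If $\lambda(x')\le-2$, this is Lemma~\ref{lem:correct}(a). Otherwise $\mu(x')=\eps(x')>0$, so that $w'=Tw$, and the claim is Lemma~\ref{lem:correct}(c).

Thus the first component of $G_t(x',v')$ is $x''=\Theta_t(x')$. Lemmas~\ref{lem:step}(a) and \ref{lem:correct}(c) yield
\[
\lambda(x'')\le\lambda(x')-6\le-3 .
\]
Hence $x''\in\K$ and $\mu(x'')=0$, which proves the first assertion. The second holds because $h_1\equiv0\in X$.

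A fixed point of $G_0$ lies in the range of $G_0\circ G_0$, so it has the form $(x,0)$ with $x\in\K$. By Lemma~\ref{lem:correct}(a) we get $\Theta_0(x)=x$, contrary to Lemma~\ref{lem:step}(b).
\end{proof}

\begin{prop}\label{prop:lip}
There is a constant $c$ such that, for all $p\in[1,\infty]$,
\[
\|G_t(x,v)-G_{\tilde t}(\tilde x,\tilde v)\|_p\le c\,\delta,\qquad\text{where }\delta=|t-\tilde t|+\|x-\tilde x\|_p+\|v-\tilde v\|_\infty .
\]
\end{prop}

\begin{proof}
We mark with a tilde the quantities associated with $(\tilde t,\tilde x,\tilde v)$, and we write $\eps=\eps(x)$ and $d=d(x)$.

We start with two observations. First, for $\eps>0$ consider the truncation
\[
\lambda_*(x):=\min\{4,\max\{\lambda(x),-3\}\}=-3-\log_L\max\bigl\{L^{-7},\cut{L^{-3}\sigma(x)/\eps}\bigr\}.
\]
By \eqref{eq:scale}, for any two points of $Q$ with $\eps,\tilde\eps>0$ we have
\begin{equation}\label{eq:lambda}
|\lambda_*(x)-\lambda_*(\tilde x)|\le\frac{c\,\|x-\tilde x\|_\infty}{\max\{\eps,\tilde\eps\}}.
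\end{equation}
In the definitions of $U$, $V$ and $\mu$ the function $\lambda$ can be replaced by $\lambda_*$. Since $0\le\mu\le\eps$, it follows in particular that $\mu$ is Lipschitz on $Q$. Second, for $\eps>0$ we have
\begin{equation}\label{eq:tail}
\sum_{i>d-1}L^{-i}\le2L\,\eps .
\end{equation}
By symmetry we may assume that $\tilde\eps\le\eps$.

\emph{Case 1: $\tilde\eps\le\eps/2$.} Then $\eps\le2(\eps-\tilde\eps)\le c\delta$. By \eqref{eq:early} and \eqref{eq:tail}, the corrections move $x$ and $\tilde x$ by at most $c\eps$ in the $\ell^1$-norm. Hence $\|\rho_w(x)-\rho_{\tilde w}(\tilde x)\|_p\le c\delta$, and therefore $\|x'-\tilde x'\|_p\le c\delta$. The second components in \eqref{eq:G} have $\ell^1$-norm at most $L\eps\le c\delta$, by Lemma~\ref{lem:step}(a).

\emph{Case 2: $\eps/2<\tilde\eps\le\eps$.} Then $0\le\tilde d-d\le c\delta/\eps$, and $\|w-\tilde w\|_\infty\le c\delta/\eps$ by \eqref{eq:scale}. Together with \eqref{eq:lambda} and Lemma~\ref{lem:clock}, this gives $|U_i-\tilde U_i|\le c\delta/\eps$ for all $i$. Moreover $U_i=\tilde U_i$ for $i\le d-1$. Using \eqref{eq:tail} we obtain
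\[
\|\bar\tau-\tilde{\bar\tau}\|_p\le\|\tau-\tilde\tau\|_p+q\sum_{i>d-1}L^{-i}\,\frac{c\delta}{\eps}\le c\delta .
\]
We can now apply \eqref{eq:lambda} to the points $(z,\bar\tau)$ and $(\tilde z,\tilde{\bar\tau})$. This gives $|V_i-\tilde V_i|\le c\delta/\eps$ for all $i$, while $V_i=\tilde V_i=0$ for $i\le d-1$. The same computation yields $\|\hat\tau-\tilde{\hat\tau}\|_p\le c\delta$, whence $\|x'-\tilde x'\|_p\le c\delta$. Finally, since $\mu(x')\le L\eps$,
\[
\|\mu(x')Tw-\mu(\tilde x')T\tilde w\|_\infty\le|\mu(x')-\mu(\tilde x')|+L\eps\,\frac{c\delta}{\eps}\le c\delta .
\]
The vector on the left has at most four nonzero entries, so the same bound holds in $\ell^p$.
\end{proof}

\subsection{Results in Banach spaces}
It remains to transfer the model to a given space.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $J$ be the countable set that indexes all the real coordinates of a point $(z,(L^{-i}\tau_i)_i,v)$. Then $Y=Q\times\Lambda$ is a bounded subset of $\ell^1(J)$.

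Write an arbitrary $\xi\in\ell^\infty(J)$ in the form $(z,(L^{-i}\tau_i)_i,v)$, with $\tau_i\in\R^q$. Define $P(\xi)$ by truncating the coordinates of $z$ to $[-1,1]$, leaving $v$ unchanged, and replacing $\tau_i$ by
\[
\cut{\tau_i}\ \text{ if }i\le6,\qquad \min\{\cut{\tau_i},\,\one-\cut{\tau_{i-7}}\}\ \text{ if }i\ge7 .
\]
The new entries with indices $i$ and $i+7$ are bounded by $\cut{\tau_i}$ and $\one-\cut{\tau_i}$, respectively. Hence $P$ is a retraction of $\ell^\infty(J)$ onto $Q\times\ell^\infty$. Since $L^{-i}\le L^{-(i-7)}$, it satisfies $\|P\xi-P\tilde\xi\|_p\le2\|\xi-\tilde\xi\|_p$ for every $p\in[1,\infty]$.

The space $E_0$ contains a normalized basic sequence $(a_j)_{j\in J}$, see \cite[Theorem~1.a.5]{LT}. Its coordinate functionals are uniformly bounded. Extending them by the Hahn--Banach theorem, we obtain bounded linear operators
\[
\mathsf A\colon E\to\ell^\infty(J),\qquad \mathsf I\colon\ell^1(J)\to E_0,\quad \mathsf I\xi=\sum_j\xi_ja_j,
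\]
such that $\mathsf A\mathsf I\xi=\xi$. After multiplying $\mathsf I$ by a small constant and $\mathsf A$ by its inverse, we may assume that $\mathsf I(Y)\subset B_0$. Put
\[
F_t=\begin{cases}
\mathsf I\circ G_{2t}\circ P\circ\mathsf A, & 0\le t\le1/2,\\
(2-2t)\,\mathsf I\circ G_1\circ P\circ\mathsf A, & 1/2\le t\le1,
\end{cases}
\]
and $A=\{s\,\mathsf I\xi:\ s\in[0,1],\ \xi\in\K\times\{0\}\}$. The set $A$ is compact. Since $P\mathsf A\mathsf I$ is the identity on $Y$, assertion (i) follows from Proposition~\ref{prop:square}.

If $\xi,\tilde\xi\in Y$ and $\eta=\|\xi-\tilde\xi\|_\infty>0$, then
\[
\|\xi-\tilde\xi\|_1\le7\eta+q\sum_{i\in\N}\min\{\eta,L^{-i}\}\le c\,\eta\log(2+1/\eta).
\]
Together with Proposition~\ref{prop:lip} for $p=\infty$, this proves (iii).

Clearly $F_1\equiv0$. If $F_0(x)=x$, then $x=\mathsf I\xi$ for some $\xi\in Y$ with $G_0(\xi)=\xi$, which is impossible. Suppose that $\|F_0(x_k)-x_k\|\to0$ for some sequence $(x_k)$. Since $F_0$ is uniformly continuous, we get $\|F_0^2(x_k)-x_k\|\to0$. By (i), a subsequence of $(x_k)$ converges, and its limit is a fixed point of $F_0$. This contradiction proves (ii).

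If $E_0$ is isomorphic to $c_0$, choose $(a_j)$ equivalent to the unit vector basis. Then $\|\mathsf I\xi\|\le c\|\xi\|_\infty$, and the Lipschitz property follows from Proposition~\ref{prop:lip} with $p=\infty$. If $E_0$ is complemented and isomorphic to $\ell^p$, choose $(a_j)$ in the same way and extend the coordinate functionals by means of a bounded projection onto $E_0$. Then $\mathsf A\colon E\to\ell^p(J)$ and $\mathsf I\colon\ell^p(J)\to E_0$ are bounded, and we use Proposition~\ref{prop:lip} with this value of $p$.
\end{proof}

The next Corollary determines exactly which Lipschitz constants guarantee a fixed point.

\begin{cor}\label{cor:sharp}
Let $C$ be the closed unit ball of an infinite-dimensional Hilbert space $H$ and let $\ell>0$. Every $\ell$-Lipschitz map $C\to C$ with a compact iterate has a fixed point if and only if $\ell\le1$.
\end{cor}

\begin{proof}
Let $\ell\le1$ and let $F$ be such a map, with $F^n$ compact. The fixed points $x_k$ of the contractions $(1-1/k)F$ satisfy $\|F(x_k)-x_k\|\to0$, hence $\|F^n(x_k)-x_k\|\to0$. A subsequence converges to a fixed point of $F$.

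Let $\ell>1$. Theorem~\ref{thm:main} gives a fixed point free Lipschitz map $F\colon H\to C$ with compact square. Choose $m\ge2$ such that $F$ is $\ell^m$-Lipschitz, and define on the Hilbert space $H^m$
\[
N(x_1,\dots,x_m)=\bigl(\ell^{1-m}F(x_m),\ \ell x_1,\dots,\ell x_{m-1}\bigr).
\]
This map is $\ell$-Lipschitz and leaves invariant the closed bounded convex set
\[
Z=\{x\in H^m:\ \|x_j\|\le\ell^{j-m}\text{ for all }j\}.
\]
The $j$-th component of $N^m(x)$ is $\ell^{j-m}F(\ell^{m-j}x_j)$, so $N^{2m}$ is compact. A fixed point of $N$ would satisfy $x_m=F(x_m)$, so there is none. Compose $N$ with the nearest point projection onto $Z$, which is nonexpansive. Since $H^m$ is isometric to $H$, conjugating by a dilation gives the required self-map of $C$.
\end{proof}

We turn to the fixed point index, whose properties for compact maps can be found in \cite{GD}. Let $C$ be as in Corollary~\ref{cor:sharp}. We call a Lipschitz homotopy $(F_t)_{t\in[0,1]}$ of self-maps of $C$ \emph{admissible} if $\bigcup_tF_t^2(C)$ is relatively compact.

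\begin{cor}\label{cor:index}
There is no integer-valued function $\operatorname{ind}$, defined on the Lipschitz self-maps of $C$ with compact square, that has the following three properties:
\begin{enumerate}[\upshape (i)]
\item \emph{(Existence)} if $\operatorname{ind}(F)\ne0$, then $F$ has a fixed point;
\item \emph{(Homotopy invariance)} $\operatorname{ind}$ is constant along admissible homotopies;
\item \emph{(Normalization)} $\operatorname{ind}(F)=1$ if $F$ is constant.
\end{enumerate}
\end{cor}

\begin{proof}
The Lipschitz homotopy of Theorem~\ref{thm:main} is admissible and joins a fixed point free map to a constant one.
\end{proof}

\begin{rem}
We do not know whether the logarithm in Theorem~\ref{thm:main}(iii) can be removed in every Banach space. Neither do we know whether the maps of Corollary~\ref{cor:sharp}, for $\ell$ close to $1$, can be chosen with compact \emph{square}.
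\end{rem}

\section{The system of parabolic equations}

We adopt the setting of \cite[Section~3]{IM}. Let $\Omega$ be a bounded Dirichlet regular domain, let $E=C_0(\Omega)$ and $\E=C([0,\tm],E)$ carry the uniform norms, and let $E_+$ and $\E_+$ be their cones of nonnegative functions. The Dirichlet Laplacian generates on $E$ a compact semigroup $S(t)$ of positive contractions. Put
\[
(\bar Su_0)(t)=S(t)u_0,\qquad(\hat Su)(t)=\int_0^tS(t-s)u(s)\,ds .
\]
The linear operator $\hat S\colon\E\to\E$ maps bounded sets to relatively compact sets, see \cite[Section~3]{IM}. Denote by $N_f$ and $N_g$ the substitution operators associated with $f$ and $g$. The mild solutions of \eqref{eq:parabolic} are the fixed points of $M=(M_1,M_2)$, where
\[
M_1=\bar S\circ\alpha+\hat S\circ N_f,\qquad M_2=\bar S\circ\beta+\hat S\circ N_g .
\]

\begin{rem}\label{rem:M2}
Suppose that $N_f$, $N_g$, $\alpha$ and $\beta$ are continuous and bounded on bounded sets, and let $\mathcal U$ be bounded. By the compactness of $S(t)$ and of $\hat S$, the values taken on $[\eps,\tm]$ by the functions in $M(\mathcal U)$ form a relatively compact set, for every $\eps>0$. The nonlocal maps treated in \cite{IM} send bounded sets with this property to relatively compact sets. For those maps, therefore, $M^2$ is completely continuous.
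\end{rem}

Fix a nonempty open set $D\subset\subset\Omega$, and put
\[
K=\{u\in\E_+:\ u(t)\ge S(t)u(0)\ \text{ for all }t\},\qquad \fl u=\inf_{x\in D}u(0,x).
\]
Theorem~2.2 of \cite{IM} implies that a completely continuous operator $N\colon K\times K\to K\times K$ has a fixed point whenever, for some $0<r<R$, it satisfies $\|N_i\|\le R$ and $\fl{N_i}>r$ for $i=1,2$. The next Theorem shows that compactness of the square is not a substitute for complete continuity, even for Lipschitz data.

\begin{thm}\label{thm:pde}
Assume that $N_f,N_g\colon\E_+\times\E_+\to\E_+$ are Lipschitz and have bounded range. Then there exist Lipschitz maps $\alpha,\beta\colon\E_+\times\E_+\to E_+$ and numbers $R>1$, $\delta>0$ such that:
\begin{enumerate}[\upshape (i)]
\item $M$ is Lipschitz and maps $\E_+\times\E_+$ into $K\times K$;
\item $\|M_i(u,v)\|\le R$ and $\fl{M_i(u,v)}\ge1$ for $i=1,2$ and all $u,v\in\E_+$;
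\item $M^2$ is compact;
\item $\|u(0)-\alpha(u,v)\|\ge\delta$ for all $u,v\in\E_+$.
\end{enumerate}
In particular, the problem \eqref{eq:parabolic} has no nonnegative mild solution.
\end{thm}

\begin{proof}
Let $E_0\subset E$ be the closed span of a sequence of nonzero functions with pairwise disjoint supports contained in $D$. Then $E_0$ is isometric to $c_0$. Let $F_0\colon E\to B_0$ be the Lipschitz map given by Theorem~\ref{thm:main}. Choose $\phi\in E$ with $0\le\phi\le2$ and $\phi=2$ on $D$, and put
\[
\Phi(u_0)=\phi+F_0(u_0-\phi),\qquad\alpha(u,v)=\Phi(u(0)),\qquad\beta(u,v)=\phi .
\]
The values of $F_0$ have norm at most $1$ and vanish outside $D$. Hence $0\le\Phi(u_0)\le3$ in $\Omega$ and $\Phi(u_0)\ge1$ in $D$. Since $S(t)$ is a positive contraction and $N_f$, $N_g$ are nonnegative, bounded and Lipschitz, we obtain (i) and (ii).

The map $\Phi$ is conjugate to $F_0$ by a translation. Thus $\Phi^2$ is compact, and (iv) holds by Theorem~\ref{thm:main}(ii). Finally, $M_1(u,v)(0)=\Phi(u(0))$, so that
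\[
M^2(u,v)=\Bigl(\bar S\,\Phi^2(u(0))+\hat S\,N_f(M(u,v)),\ \ \bar S\phi+\hat S\,N_g(M(u,v))\Bigr).
\]
Each term on the right ranges in a relatively compact set, which proves (iii).
\end{proof}

\begin{rem}
The condition constructed in Theorem~\ref{thm:pde} depends on $u(0)$ itself. It lies outside the class considered in \cite{IM}, where the measures defining $\alpha$ and $\beta$ have no atom at $t=0$. The passage from $M$ to a completely continuous operator in \cite{IM} thus relies on more than the compactness of $M^2$, and by Corollary~\ref{cor:index} it cannot be replaced by a general index theory.
\end{rem}

\end{document}
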